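\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\ii}{\mathrm{i}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title[Almost periodicity for NLW with a random potential]{Almost periodicity of small smooth solutions for 1-dimensional nonlinear wave equation with a random potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the 1-dimensional nonlinear wave equation with a Gaussian multiplicative potential, near an elliptic equilibrium. We prove that any small solution which is smooth enough in time, and is prescribed independently of the potential, is almost periodic for all time with high probability. The nonlinearity needs no parity and no regularity in $x$. In particular this local equation has full dimensional invariant tori whose actions decay like a power. The proof combines time-averaged coordinates with a KAM iteration that imposes no Diophantine condition.
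\end{abstract}

\maketitle

\section{Introduction and main results}

We study the nonlinear wave equation (NLW)
\begin{equation}\label{nlw}
u_{tt}=u_{xx}-V(x)u-f(x,u),\qquad u(t,0)=u(t,\pi)=0,
\end{equation}
for $x\in[0,\pi]$. Here $f=\sum_{k\ge2}f_k(x)u^k$, with real measurable coefficients satisfying $\|f_k\|_{L^\infty}\le C^k$. The potential is the random function
\begin{equation}\label{pot}
V(x)=m+\psi(x)\sum_{n\ge1}V_n\cos nx,\qquad V_n=c_n+\kappa n^{-\beta}Y_n,
\end{equation}
where the $Y_n$ are independent standard Gaussian variables. The numbers $m\in\mathbb R$, $\kappa>0$, $\beta>1/2$ and the real sequence $c\in\ell^2$ are arbitrary. The function $\psi$ is real, smooth, even and $2\pi$-periodic, with $\psi(x)+\psi(\pi-x)=2$. The main case is $\psi=1$; then $V$ is an arbitrary $L^2$ potential plus a noise of any strength and any finite smoothness. One may also take $\psi=0$ on $[x_0,\pi]$ for any $x_0>\pi/2$.

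Let $\mathcal E$ be the event that the Dirichlet operator $-\partial_x^2+V$ is positive, so that $u=0$ is an elliptic equilibrium. On $\mathcal E$ denote its eigenvalues by $\lambda_n^2$, $\lambda_n>0$, and its normalized eigenfunctions by $\phi_n$, $\phi_n'(0)>0$. We write $\langle u,v\rangle=\int_0^\pi uv\,dx$ and give $\mathbb T^\infty$ the product topology.

\begin{defn}\label{def:w}
Fix a real even $\chi\in C_c^\infty(-1,1)$ with $\int\chi=1$. The \emph{amplitudes} and the \emph{averaged amplitudes} of a solution $u$ are
\[
z_n(t)=\frac12\Big\langle u+\frac{u_t}{\ii\lambda_n},\phi_n\Big\rangle,\qquad
w_n(t)=\int\chi(\tau)e^{-\ii\lambda_n\tau}z_n(t+\tau)\,d\tau .
\]
\end{defn}

For the linear equation $w_n=z_n$, and $I_n=2\lambda_n|w_n|^2$ is the $n$-th action. For \eqref{nlw} the $w_n(0)$ are coordinates on the set of small solutions (Lemma \ref{lem:avg}). They measure smoothness in time: if $u$ has $s$ time derivatives in $L^2$, integration by parts gives $w_n=O(n^{-s})$. Our main result is the following.

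\begin{thm}\label{main}
There is $s_0=s_0(\beta)$ with the following property. Let $s\ge s_0$ and $\vartheta>0$, and let $\epsilon>0$ be small enough. Prescribe a solution $u$ of \eqref{nlw} by deterministic data of one of three kinds:
\begin{enumerate}
\item[(a)] its averaged amplitudes $w_n(0)$, with $|w_n(0)|\le\epsilon n^{-s}$;
\item[(b)] \emph{($s$ an integer)} a real force $g$ supported in $-2\le t\le-1$, with $\|g\|_{H^s(\mathbb R;L^2)}\le\epsilon$. The force is added to the right side of \eqref{nlw}, the string is at rest for $t\le-2$, and $u$ is the free motion which results for $t\ge-1$;
\item[(c)] \emph{($s$ an integer, $f$ independent of $x$)} Cauchy data of norm at most $\epsilon$ in $H^{s+1}\times H^s$, supported in a fixed compact subinterval of $(0,\pi)$ near which $\psi=0$.
\end{enumerate}
Then on $\mathcal E$, outside an event of probability less than $\vartheta$, the following holds.
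\begin{enumerate}
\item[(1)] The solution is global and almost periodic. More precisely, $(u,u_t)(t)=U(\omega t)$, where $U:\mathbb T^\infty\to H^1_0\times L^2$ is continuous and $U(\theta+\omega t)$ is a solution for every $\theta$. The $\omega_n$ are rationally independent and $|\omega_n-\lambda_n|\le\epsilon^{1/5}/n$.
\item[(2)] For all $n\ge1$ and $t\in\mathbb R$, $\ |w_n(t)-e^{\ii\omega_nt}w_n(0)|\le\epsilon^{6/5}n^{-s}$.
\item[(3)] If $|w_n(0)|\ge\epsilon^{11/10}n^{-s}$ for all $n$, then $U$ is injective, so the orbit is dense in a full dimensional invariant torus.
\end{enumerate}
The exceptional event depends on the data, but the threshold for $\epsilon$ does not.
\end{thm}

\begin{cor}\label{cor}
Let $s\ge s_0$.
\begin{enumerate}
\item[(i)] Almost surely on $\mathcal E$, there are arbitrarily small $\epsilon$ for which \eqref{nlw} has a full dimensional invariant torus on which $\frac12\epsilon n^{-s}\le|w_n|\le2\epsilon n^{-s}$ for all $n$. Thus $I_n\asymp\epsilon^2n^{1-2s}$.
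\item[(ii)] Let $\mu$ be any probability measure on $\prod_n\{|w_n|\le n^{-s}\}$. As $\epsilon\to0$, the $\mu$-measure of the set of $w$ for which the solution with averaged amplitudes $\epsilon w$ is almost periodic tends to $1$ in probability on $\mathcal E$.
\end{enumerate}
\end{cor}

For the Fourier multiplier model of Cong and Yuan \cite{CY21}, the same proof applies to all small Cauchy data of sufficient finite smoothness.

\begin{thm}\label{mult}
Consider the Dirichlet problem for $u_{tt}=u_{xx}-V*u-f(u)$. Let $f=O(u^3)$ be odd and real analytic, and let $V*\sin nx=V_n\sin nx$ with $V_n$ independent and uniform in $[0,1]$. Let $s$ be large and $\epsilon$ small. Fix any Cauchy data whose sine coefficients satisfy $|u_{0,n}|+|u_{1,n}|/n\le\epsilon n^{-s}$. Then with probability at least $1-\epsilon^{1/1000}$, conclusions \emph{(1)--(3)} hold with $z_n$ in place of $w_n$.
\end{thm}

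KAM theory for PDEs began with equations such as \eqref{nlw}. Finite dimensional tori were found by Kuksin \cite{K87} and Wayne \cite{W90} for typical potentials, and by P\"oschel \cite{P96} for constant ones. Dong, Jian and Yuan \cite{DJY26} recently treated a white noise potential. These tori carry only special solutions. For general small smooth data, normal forms control the motion up to times $\epsilon^{-M}$; see Bourgain \cite{B96} and Bambusi--Gr\'ebert \cite{BG06}.

Almost periodic solutions with a multiplicative potential were constructed by Bourgain \cite{B96} for NLW and by P\"oschel \cite{P02} for a Schr\"odinger equation (NLS). Their actions decay superexponentially. Kuksin \cite[Problem 7.1]{K04} asked whether full dimensional tori exist with $I_n\sim n^{-C}$. Later progress on the decay rate replaced the potential by a Fourier multiplier. Bourgain \cite{B05} obtained the decay $e^{-\sqrt n}$ for NLS (see also \cite{BMP21}). Cong and Yuan \cite{CY21} obtained $e^{-n^\theta}$ for NLW, and Cong \cite{C24} obtained $e^{-\ln^\sigma n}$, $\sigma>2$, for NLS. Biasco, Massetti and Procesi \cite{BMP23} reached finite regularity on sparse sets of modes.

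Closest to Theorem \ref{main} is the work of Biasco, Corsi, Gentile and Procesi \cite{BCGP24}. They show that for NLS with a random multiplier most small Gevrey data give almost periodic solutions. Without external parameters, tori of infinite and of full dimension with very fast decay are known for NLS \cite{BGR24,BP26}. In the other direction, Tong and Li \cite{TL26} found a multiplier which satisfies Bourgain's Diophantine condition, but for which tori with polynomial decay do not persist. Theorem \ref{main} and Corollary \ref{cor} answer Kuksin's question for the local equation \eqref{nlw}. They also show that almost periodicity is the typical behaviour of its small smooth solutions.

There are two difficulties. The first is that a potential which moves $\lambda_n$ by a power of $n$ has only finite smoothness. Its eigenfunctions obey no momentum rule, and fast decay of the $z_n$ is destroyed by the flow. We show that the equations for the $w_n$ obey an approximate conservation law for the \emph{time} frequency, which does the work of momentum. This uses only Bessel's inequality and the boundedness of the $\phi_n$. The new coordinates need not be symplectic, so we use reversibility, as in \cite{BBP14}. Regularity in time replaces regularity in space also in the theory of periodic solutions \cite{BB06}.

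The second difficulty is that Diophantine conditions as in \cite{B05,CY21} cost a fixed power of every mode at every step, which polynomial weights cannot pay. We leave the terms with small divisors in the perturbation, and we measure the perturbation in an $\ell^p$ quasi-norm with small $p$. At each step the parameter set is cut into small cells, and any given term has a small divisor on few of them. By Markov's inequality, on most cells these terms carry a small fraction $x$ of the $p$-th power of the norm. Their norm is then smaller by the factor $x^{1/p}$, and no regularity is lost.

The use of exponents below one is inspired by the fractional moments of Aizenman and Molchanov \cite{AM93}; such moments also serve in \cite{TL26} for a single normal form step. From \cite{B05} we take the expansion in $J_n=I_n-I_n(0)$. Suprema along diagonals of matrices are related to \cite{EK10}, and high modes in the divisors are treated as in \cite{P96}.

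Our $s_0$ is large, about $3\cdot10^5(\beta+2)$. When $\psi=1$, a fixed smooth Cauchy datum generally produces a solution with only about $\beta$ time derivatives, and we do not cover that case. We do not discuss linear stability.

\section{The KAM theorem}

\subsection{Notations, statement and norms}

Let $\mathbb Z^*=\mathbb Z\setminus\{0\}$ and $\langle a\rangle=1+|a|$. Frequencies and angles are extended to $\mathbb Z^*$ as odd sequences, and weights as even ones. A point $w\in\mathbb C^{\mathbb Z^*}$ is \emph{physical} if $w_{-a}=\overline{w_a}$. For $\cC\subset\ell^\infty$, we denote by $\cC(r)$ its complex $r$-neighbourhood in $\ell^\infty$.

Fix $\alpha>0$ and $C_0\ge2$. Let $\Pi=\prod_n\Delta_n\subset\ell^\infty$ be a product of real intervals with $|\Delta_n|\ge n^{-\alpha}/C_0$ and $|\Delta_n|\to0$. It carries the uniform product probability. We consider the system
\begin{equation}\label{ode}
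\dot w_a=\ii\lambda_aw_a+\ii X_a(w),\qquad
X_a(w)=\sum_{d\ge2}\ \sum_{\ba\in(\mathbb Z^*)^d}X_{a,\ba}\,w_{a_1}\cdots w_{a_d}.
\end{equation}
The functions $\lambda_n(V)$ and $X_{a,\ba}(V)$ are holomorphic on $\Pi(1/C_0)$ and real for real $V$. Writing $\Sigma\ba=a_1+\dots+a_d$, we assume:
\begin{enumerate}
\item[(H1)] $|\lambda_n-n|\le C_0/n$.
\item[(H2)] There are numbers $\gamma_n\in[n/C_0,C_0n]$ and a real operator $\mathcal T$ on $\ell^\infty$, with $\|\mathcal T\|\le C_0$, such that $\|D_V(\gamma_n\lambda_n)_n\,\mathcal T-I\|\le1/10$ on $\Pi$. For every $L\ge1$, $\mathcal T$ maps sequences supported in $[1,L]$ to sequences supported in $[1,C_0L]$.
\item[(H3)] $X_{-a,-\ba}=-X_{a,\ba}$ and $|X_{a,\ba}|\le C_0^d\,|a|^{-1}\langle a-\Sigma\ba\rangle^{-2s}$.
\end{enumerate}
Put
\[
p=\frac1{3000},\qquad\eta=\frac p{10(1+\alpha)},\qquad K=\frac5\eta .
\]
In this section $C$ denotes constants depending only on $\alpha,s,C_0$, and $\epsilon$ is small in terms of the same quantities.

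\begin{thm}\label{kam}
Assume \emph{(H1)--(H3)} with $s\ge2K+2/p$. Let $w^0(V)$ be holomorphic on $\Pi(1/C_0)$ and physical for real $V$, with $|w^0_a|\le\epsilon|a|^{-s}$. Then for $V\in\Pi$ outside a set of measure at most $2\epsilon^{1/960}$, there are rationally independent real $\omega_n$ and a continuous map $W:\mathbb T^\infty\to\ell^1$, with physical values, such that $W(0)=w^0$, every $W(\theta+\omega t)$ solves \eqref{ode}, and
\begin{equation}\label{kamest}
|\omega_n-\lambda_n|\le C\epsilon^{1/4}/n,\qquad|W_a(\theta)-e^{\ii\theta_a}w^0_a|\le C\epsilon^{49/40}|a|^{-s}.
\end{equation}
If $|w_a^0|\ge\epsilon^{6/5}|a|^{-s}$ for all $a$, then $W$ is injective.
\end{thm}

We now define the norms. They depend on $\sigma\in[1,2]$, $N\ge1$ and $0<\rho\le2^{-1/p}$, through the weights
\[
b_n=2^{1/p}\epsilon n^{-s},\qquad\hat b_n=\sigma b_n(1+n/N)^K .
\]
Let $\mathcal Q$ be any set of parameters, and let $\xi_n$ be functions on $\mathcal Q$ with $|\xi_n|^p\le b_n^{2p}/2$. In the variables $v=(v_a)_{a\in\mathbb Z^*}$ put $J_n=v_nv_{-n}-\xi_n$. Every polynomial in $v$ is a unique combination of the monomials
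\[
\cM=\cM_{\ell k}=\prod_{\ell_n>0}v_n^{\ell_n}\prod_{\ell_n<0}v_{-n}^{-\ell_n}\prod_nJ_n^{k_n},
\]
where $\ell_n\in\mathbb Z$ and $k_n\ge0$. The degree of $\cM$ is $\sum(|\ell_n|+2k_n)$, and its weight is $\wt\cM=\prod\hat b_n^{|\ell_n|}(\rho\hat b_n^2)^{k_n}$.

We write vector fields as $v\mapsto A(v)v$, where $A=(A_{aa'})$ is a matrix of series $A_{aa'}=\sum A^{\cM}_{aa'}\cM$. The matrix is not determined by the field, and we regard it as part of the data. The coefficients $A^{\cM}_{a,a-j}$ with fixed $\cM$ and $j$ form the \emph{class} $(\cM,j)$.

\begin{defn}
For a series $g=\sum g^{\cM}\cM$ let $\|g\|^p=\sum_{\cM}(\wt\cM\,\sup_{\mathcal Q}|g^{\cM}|)^p$. For a matrix let $\|A\|^p=\sum_{\cM,j}[A]_{\cM,j}^p$, where
\[
[A]_{\cM,j}=\wt\cM\,\Big(1+\frac{|j|}N\Big)^K\sup_{a}\sup_{\mathcal Q}\ |a|\,\frac{b_{a-j}}{b_a}\,|A^{\cM}_{a,a-j}| .
\]
A \emph{phase} is a diagonal matrix $\Theta$ whose entries satisfy $\Theta_{-a}=-\Theta_a$. A \emph{pair} $R=(\Theta,G)$ consists of a phase and a matrix. It stands for the matrix $\Theta+G$, and
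\[
\tn R^p=\|\Theta\|^p+(\|G\|/\rho)^p .
\]
\end{defn}

The $p$-th powers of these quasi-norms are subadditive and define complete metrics. Put $\partial_Ag=\sum_a(Av)_a\,\partial g/\partial v_a$, acting on matrices entrywise. For a pair $F=(T,E)$ put $\Phi_F(v)=e^{T(v)}(1+E(v))v$.

Let $\mathbb D$ be the open unit ball, in independent variables $(v,J)$, for the norm
\[
\max\Big\{\sup_a\frac{|v_a|}{b_a},\ \sup_n\frac{|J_n|}{\rho b_n^2}\Big\}.
\]
Let $\dist(v,v')$ be the distance between $(v,J(v))$ and $(v',J(v'))$ in this norm, and let $D=\{v:(v,J(v))\in\frac12\mathbb D\}$.

\begin{lem}\label{basic}
\begin{enumerate}
\item[(i)] $\|gg'\|\le\|g\|\|g'\|$, $\ \|AB\|\le\|A\|\|B\|$, and $\|(Av)_a\|\le\|A\|\hat b_a$.
\item[(ii)] If $A$ has degree at most $d$, then $\|\partial_RA\|\le d^{1/p}\tn R\,\|A\|$.
\item[(iii)] If $\sigma'<\sigma$ and $\tn F_{\sigma'}^p\le(\sigma-\sigma')/C$, then $\|g\circ\Phi_F\|_{\sigma'}\le\|g\|_\sigma$ and $\|A\circ\Phi_F\|_{\sigma'}\le\|A\|_\sigma$.
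\item[(iv)] On $\mathbb D$, $g$ is holomorphic, $|g|\le\|g\|$ and $|(A(v,J)v)_a|\le\|A\|b_a$. On $D$, $g$ has Lipschitz constant at most $C\|g\|$, $\ |\partial_Rg|\le C\tn R\|g\|$, and $\dist(\Phi_F(v),v)\le C\tn F$ if $\tn F\le1$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) A product of two monomials is a monomial times factors $v_nv_{-n}=\xi_n+J_n$. Since $|\xi_n|^p+(\rho\hat b_n^2)^p\le\hat b_n^{2p}$, expanding these factors does not increase the norm. This gives the first bound. In a product of matrices the offsets $j$ add, the weight $(1+|j|/N)^K$ is submultiplicative, and the ratios of the $b_a$ multiply. This gives the second bound. The third follows from
\begin{equation}\label{ratio}
\frac{\hat b_{a-j}}{\hat b_a}\le\frac{b_{a-j}}{b_a}\Big(1+\frac{|j|}N\Big)^K .
\end{equation}

The operations in (ii) and (iii) act on the monomials only, in the same way for all $a$ and $j$. So it suffices to estimate them on one monomial.

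(ii) By (i), $\|\partial_Rv_a\|\le\tn R\hat b_a$. A phase annihilates $J_n$, so $\partial_RJ_n=v_{-n}(Gv)_n+v_n(Gv)_{-n}$ and $\|\partial_RJ_n\|^p\le2\tn R^p(\rho\hat b_n^2)^p$. Now use Leibniz' rule.

(iii) Since $T_n+T_{-n}=0$, we have $J_n\circ\Phi_F=(v+Ev)_n(v+Ev)_{-n}-\xi_n$. Hence, in the norm with $\sigma'$,
\[
\|v_a\circ\Phi_F\|^p\le(1+C\tn F^p)\hat b_a^p,\qquad\|J_n\circ\Phi_F\|^p\le(1+C\tn F^p)(\rho\hat b_n^2)^p .
\]
By assumption $1+C\tn F^p\le(\sigma/\sigma')^p$, and (i) concludes.

(iv) The first two bounds hold because $b_n\le\hat b_n$ and the $\ell^1$ norm is at most the $\ell^p$ quasi-norm. The others follow from Cauchy's estimate and the above formulas for $\partial_RJ_n$ and $J_n\circ\Phi_F$.
\end{proof}

To express reversibility, put $(v^*)_a=v_{-a}$ and $A^*_{aa'}(v)=A_{-a,-a'}(v^*)$. We call $A$ \emph{even} if $A^*=A$ and \emph{odd} if $A^*=-A$. A pair is even or odd if both components are. One has $(AB)^*=A^*B^*$ and $(\partial_BA)^*=\partial_{B^*}A^*$, and $\Phi_F$ commutes with $*$ when $F$ is even. We call a matrix \emph{real} if its coefficients are holomorphic in $V$ and real for real $V$.

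\subsection{The homological equations}\label{sec:hom}

The parameters of step $\nu\ge0$ are
\[
\delta_\nu=\epsilon^{4^{\nu-1}},\quad\rho_\nu=\delta_\nu^2,\quad r_\nu=\delta_\nu^{1/40},\quad N_\nu=\delta_\nu^{-\eta},\quad\sigma_\nu=1+2^{-\nu},\quad\varsigma_\nu=\sum_{l<\nu}\delta_l^{1/2}.
\]
We omit the index $\nu$ and write $+$ for $\nu+1$. Thus $\delta_+=\delta^4$ and $r_+=r^4$. Let $\sigma'=(\sigma+\sigma_+)/2$.

The \emph{cells} of step $\nu$ are obtained from those of step $\nu-1$ (from $\Pi$ if $\nu=0$) by cutting each side longer than $r$ into equal pieces of length in $(r/2,r]$. There are finitely many cells, because $|\Delta_n|\to0$. The $n$-th side of a cell has length between $\min(|\Delta_n|,r/2)$ and $r$.

Suppose that for a cell $\cC$ of step $\nu$ we are given a system $\dot v=\ii(\Omega+R(v))v$, with $\Omega=\operatorname{diag}(\Omega_a)$, and a point $v^\nu$. Both are holomorphic on $\cC(r)$. For real $V$, $\Omega$ is real and $v^\nu$ is physical. We take $\xi_n=v^\nu_nv^\nu_{-n}$ and assume:
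\begin{enumerate}
\item[(A$_\nu$)] $n|\Omega_n-\lambda_n|\le\varsigma$ on $\cC(r)$, and $n\|D_V(\Omega_n-\lambda_n)\|\le\varsigma$ on $\cC(r/2)$;
\item[(B$_\nu$)] $|v^\nu_a|\le(1+\varsigma)\epsilon|a|^{-s}$;
\item[(C$_\nu$)] $R=(\Theta,G)$ is an odd real pair, and $\tn R_{\sigma,\rho,N}\le\delta$ on $\cC(r)$.
\end{enumerate}
Note that (B$_\nu$) implies $|\xi_n|^p\le b_n^{2p}/2$.

We look for pairs $F=(T,E)$ and $R'=(\Theta',G')$ such that $\Phi=\Phi_F$ carries the field $(\Omega+R')v$ to the field $(\Omega+R)v$. With $B=e^T(1+E)$, it suffices that
\begin{equation}\label{conj}
\partial_{\Omega+R'}B+B(\Omega+R')=(\Omega+R\circ\Phi)B .
\end{equation}
Let $\mathcal LA=\partial_\Omega A+A\Omega-\Omega A$. We claim that \eqref{conj} follows from
\begin{equation}\label{hom}
\begin{aligned}
\mathcal LT+\Theta'&=\Theta\circ\Phi-\partial_{R'}T,\\
\mathcal LE+G'&=e^{-T}(G\circ\Phi)e^T(1+E)-\partial_{R'}E-EG'-E\Theta'+\Theta'E .
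\end{aligned}
\end{equation}
Indeed, multiply \eqref{conj} by $e^{-T}$ on the left. The first equation says $\partial_{\Omega+R'}T=\Theta\circ\Phi-\Theta'$. After this is substituted, what remains is the second equation.

Let $\mathbf 1_n$ be the $n$-th unit vector and $\mathbf 1_{-n}=-\mathbf 1_n$. The operator $\mathcal L$ multiplies the coefficient of $\cM_{\ell k}$ in the entry $(a,a-j)$ by the divisor
\[
\Omega\cdot h=\Omega\cdot\ell+\Omega_{a-j}-\Omega_a,\qquad h=\ell+\mathbf 1_{a-j}-\mathbf 1_a .
\]
Such a term is \emph{resonant} if $h=0$. A class $(\cM,j)$ is \emph{short} if $|j|$, the degree of $\cM$ and all indices $n$ occurring in $\cM$ are at most $N_+$. There are finitely many short classes. Let $\cC_+\subset\cC$ be a cell of step $\nu+1$. A short class is \emph{bad on $\cC_+$} if one of its nonresonant terms has $|\Omega\cdot h|<r^3$ somewhere in $\cC_+(r_+)$.

Let $\mathsf P$ be the projection which, over $\cC_+(r_+)$, keeps the nonresonant terms of the short classes that are not bad on $\cC_+$. It commutes with $*$, while $\mathcal L$ reverses parity. Both preserve phases, because $h=\ell$ does not depend on $a$ when $j=0$. We solve \eqref{hom} with a single unknown pair $S$, by setting
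\begin{equation}\label{ansatz}
F=\mathcal L^{-1}\mathsf PS,\qquad R'=(1-\mathsf P)S .
\end{equation}
Then \eqref{hom} reads $S=\mathcal N(S)$, where $\mathcal N(S)$ is the pair formed by the two right sides. As $F$ has finitely many classes, each component of $\Phi_F$ is an entire function of finitely many $v_a$.

\subsection{Solution of the homological equations}

It is essential that we solve the equation on all subcells at once, with the supremum over the subcells inside the norm.

\begin{lem}\label{solve}
Let $\mathcal Q$ be the disjoint union of the sets $\cC_+(r_+)$ over all cells $\cC_+\subset\cC$, and use the norm $(\sigma',\rho,N)$ on $\mathcal Q$. Then $S=\mathcal N(S)$ has an odd real solution with $\tn S\le C\delta$ and $\tn F\le\delta^{9/10}$.
\end{lem}

\begin{proof}
Suppose $\tn S\le\delta^{3/4}$. Then $\tn{R'}\le\delta^{3/4}$ and $\tn F\le r^{-3}\tn S\le\delta^{2/3}$, and $F$ has degree at most $N_+$. Since $\delta_\nu^{2p/3}\ll2^{-\nu}$, Lemma \ref{basic}(iii) applies. Using also (i), (ii) and $N_+^{1/p}\le\delta^{-2/5}$, we get
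\begin{equation}\label{Nbound}
\tn{\mathcal N(S)}\le C\delta+CN_+^{1/p}\tn{R'}\,\tn F\le C_1\delta .
\end{equation}

Let $S_0\ne S_1$ lie in the ball of radius $C_1\delta$. Put $S_\zeta=S_0+\zeta(S_1-S_0)$ for complex $|\zeta|\le\zeta_0:=\delta^{4/5}/\tn{S_1-S_0}$. We regard $\zeta$ as one more parameter. On the enlarged parameter set $\tn{S_\zeta}\le\delta^{3/4}$, so \eqref{Nbound} holds there. Each coefficient of $\mathcal N(S_\zeta)$ is holomorphic in $\zeta$. Schwarz' lemma, applied to each coefficient, gives
\[
\tn{\mathcal N(S_1)-\mathcal N(S_0)}\le2C_1\delta/\zeta_0=2C_1\delta^{1/5}\tn{S_1-S_0}.
\]
So $\mathcal N$ is a contraction of the ball. If $S$ is odd and real, then $F$ is even and real, and $\mathcal N(S)$ is odd and real. Hence so is the fixed point. Finally $r^{-3}C_1\delta\le\delta^{9/10}$.
\end{proof}

The numbers $[S]^p_{\cM,j}$, which add up to $\tn S^p$, do not depend on the subcell. We call $\cC_+$ \emph{good} if
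\begin{equation}\label{good}
\sum_{(\cM,j)\text{ bad on }\cC_+}[S]^p_{\cM,j}\le r^{1/6}\tn S^p .
\end{equation}
By Lemma \ref{badprob} below, each short class is bad on subcells of total relative measure at most $r^{1/3}$. So the mean of the left side of \eqref{good} is at most $r^{1/3}\tn S^p$. By Markov's inequality,
\begin{equation}\label{markov}
\text{the good subcells fill a fraction at least $1-r^{1/6}$ of }\cC .
\end{equation}

\subsection{The new point, frequency and perturbation}

Fix a good cell $\cC_+$ and restrict the parameter to $\cC_+(r_+)$.

\begin{lem}\label{point}
There is a holomorphic $v^+$, physical for real $V$, with $\Phi(v^+)=v^\nu$ and $\dist(v^+,v^\nu)\le C\delta^{9/10}$.
\end{lem}

\begin{proof}
For $(v,J)\in\mathbb D$ put $y=E(v,J)v$ and
\[
\Gamma(v,J)=\Big(e^{-T(v,J)}v^\nu-y,\ \ \big(-v_ny_{-n}-v_{-n}y_n-y_ny_{-n}\big)_n\Big).
\]
By Lemma \ref{basic}(iv), $\Gamma$ maps $\mathbb D$ into the $C\tn F$-neighbourhood of $(v^\nu,0)\in\frac14\mathbb D$. By Cauchy's estimate it is a contraction of $\frac12\overline{\mathbb D}$. At its fixed point $e^T(v+y)=v^\nu$, so $(v+y)_n(v+y)_{-n}=\xi_n$. The second equation then gives $J=J(v)$, and hence $\Phi(v)=v^\nu$. Holomorphy follows by iteration. For real $V$ the map $\Gamma$ commutes with $(v,J)\mapsto(\overline{v^*},\overline J)$, so the fixed point is physical.
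\end{proof}

\begin{lem}\label{new}
There are $\Omega^+$ and $R_+$ with $(\Omega^++R_+)v=(\Omega+R')v$, such that $n|\Omega_n^+-\Omega_n|\le C\delta$ and \emph{(C$_{\nu+1}$)} holds with $\xi^+_n=v^+_nv^+_{-n}$.
\end{lem}

\begin{proof}
Write $R'=R^{\rm res}+R^{\rm rem}$, where $R^{\rm res}$ consists of the resonant terms. Every term of $R^{\rm rem}$ lies in a class which is bad or not short. We pass to the norm $(\sigma_+,\rho,N_+)$, which increases no weight.

By \eqref{good}, the bad classes have norm at most $r^{1/(6p)}C\delta\le\delta^{13}$. If a class has $|j|>N_+$, or contains an index $n>N_+$, its weight is multiplied by at most $(2N/N_+)^K=2^K\delta^{15}$. If its degree exceeds $N_+$, its weight is multiplied by at most $(\sigma_+/\sigma')^{N_+}\le\delta^{15}$. Therefore
\begin{equation}\label{rem}
\tn{R^{\rm rem}}_{\sigma_+,\rho,N_+}\le\delta^{12}.
\end{equation}

A resonant term with $j=0$ is diagonal and depends on $J$ only. Consider a resonant term with coefficient $c$ in an entry $(a,a')$, $a'\ne a$. Its monomial is $v_av_{-a'}J^k$, so it contributes $c\,(\xi_{|a'|}+J_{|a'|})J^kv_a$ to the $a$-th component of the field. We move it to the diagonal entry $(a,a)$. By \eqref{ratio} this does not increase its norm. Moreover a class with $j\ne0$ contains at most two resonant terms. Thus $R^{\rm res}v=Z(J)v$, where $Z$ is diagonal, odd and real, and $\|Z\|\le C\delta$. An odd diagonal matrix which depends only on $J$ is a phase.

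Next we substitute $J_n=J_n^++\xi_n^+-\xi_n$. By Lemma \ref{point}, $|\xi^+_n-\xi_n|\le C\delta^{9/10}\rho b_n^2$. So the substitution does not increase $\|\cdot\|$ if we replace $\rho$ by $\rho'=2^{-1/p}\rho$. Put
\[
\Omega^+=\Omega+Z|_{J^+=0},\qquad R_+=\big(Z-Z|_{J^+=0},\,0\big)+R^{\rm rem}.
\]
Then $n|\Omega^+_n-\Omega_n|\le C\delta$. Finally we lower $\rho'$ to $\rho_+=\delta^6\rho$. This does not increase $\|\cdot\|$, and it gains a factor $\rho_+/\rho'$ on $Z-Z|_{J^+=0}$. With \eqref{rem},
\[
\tn{R_+}_{\sigma_+,\rho_+,N_+}\le C\big(\delta\cdot\delta^6+\delta^{12}\rho/\rho_+\big)\le\delta^4.\qedhere
\]
\end{proof}

\subsection{Iteration and convergence}

\begin{lem}\label{iter}
If \emph{(A$_\nu$)--(C$_\nu$)} hold on $\cC$, then \emph{(A$_{\nu+1}$)--(C$_{\nu+1}$)} hold on every good $\cC_+\subset\cC$. The map $\Phi_\nu=\Phi_F$ carries the new field to the old one, and $\Phi_\nu(v^{\nu+1})=v^\nu$. For every series $g$, the norm of $g\circ\Phi_\nu$ at step $\nu+1$ is at most the norm of $g$ at step $\nu$.
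\end{lem}

\begin{proof}
(A$_{\nu+1}$) follows from Lemma \ref{new} and Cauchy's estimate, since $C\delta/r_+\le\delta^{1/2}$. (B$_{\nu+1}$) follows from Lemma \ref{point}. The last claim follows from Lemma \ref{basic}(iii) and the changes of norm made in Lemma \ref{new}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kam}]
\emph{The first step.} Let $(G_0)_{aa'}$ be the sum of $X_{a,\ba}v_{a_1}\cdots v_{a_d}/v_{a'}$ over the words $\ba$ whose first entry of largest modulus equals $a'$. Then $X(v)=G_0(v)v$, and $G_0$ is odd and real.

Fix $d$, the position of that entry, the other $d-1$ entries, and $j=a-a'$. Then $q=a-\Sigma\ba$ is fixed. We have $|a|\le d|a'|+|q|$, so $b_{a'}/b_a\le(d\langle q\rangle)^s$. Also $\langle j\rangle\le\langle q\rangle\prod\langle a_l\rangle$, where the product runs over the other entries. By (H3),
\[
\|G_0\|^p\le\sum_{d\ge2}d\,(C_0^dd^s)^p\sum_{q\in\mathbb Z}\langle q\rangle^{(K-s)p}\Big(\sum_{a\in\mathbb Z^*}\big(2b_a\langle a\rangle^{2K}\big)^p\Big)^{d-1}\le C\epsilon^p .
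\]
So $R_0=(0,G_0)$ has $\tn{R_0}\le C\epsilon/\rho_0=C\epsilon^{1/2}\le\delta_0$. Thus (A$_0$)--(C$_0$) hold on every cell of step $0$, with $\Omega=\lambda$ and $v^0=w^0$.

We apply Lemma \ref{iter} repeatedly and keep only good cells. By \eqref{markov}, the discarded set has measure at most $\sum r_\nu^{1/6}\le2\epsilon^{1/960}$. Fix a $V$ which is never discarded.

\emph{Convergence.} The frequencies $\Omega^\nu$ converge to some $\omega$, with $n|\omega_n-\Omega^\nu_n|\le C\delta_\nu$. Let $\Psi_\nu=\Phi_0\circ\dots\circ\Phi_{\nu-1}$. By Lemma \ref{iter}, its $a$-th component has norm at most $2\langle a\rangle^Kb_a$ at step $\nu$. For $\sup_n|\operatorname{Im}\theta_n|<1$ put
\[
W^\nu(\theta)=\Psi_\nu(e^{\ii\theta}v^\nu),\qquad(e^{\ii\theta}v)_a=e^{\ii\theta_a}v_a .
\]
The map $v\mapsto e^{\ii\theta}v$ preserves $v_nv_{-n}$, and $\dist_l\le\dist_{l+1}$. Hence Lemmas \ref{basic}(iv) and \ref{point} give, by downward induction on $l\le\nu$,
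\begin{equation}\label{chain}
\dist_l\big(\Phi_l\circ\dots\circ\Phi_{\nu-1}(e^{\ii\theta}v^\nu),\ e^{\ii\theta}v^l\big)\le C\sum_{l\le l'<\nu}\delta_{l'}^{9/10}.
\end{equation}
In particular these points lie in $D_l$. The Lipschitz bound of Lemma \ref{basic}(iv) for $\Psi_\nu$ now gives $|W_a^{\nu+1}-W_a^\nu|\le C\delta_\nu^{9/10}\langle a\rangle^Kb_a$. So $W^\nu$ converges uniformly in $\ell^1$ to a map $W$.

Each $W^\nu_a$ depends on finitely many angles, so $W$ is continuous on $\mathbb T^\infty$. Its values there are physical, and $W(0)=w^0$. Taking $l=0$ in \eqref{chain} gives \eqref{kamest}, also for complex $\theta$.

\emph{The equation.} Let $\theta$ be real and $w(t)=W^\nu(\theta+\Omega^\nu t)$. The map $\Psi_\nu$ carries the field of step $\nu$ to that of \eqref{ode}. Hence
\[
\dot w_a-\ii\lambda_aw_a-\ii X_a(w)=-\ii\,\partial_{R_\nu}(\Psi_\nu)_a=O(\delta_\nu\langle a\rangle^Kb_a),
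\]
by Lemma \ref{basic}(iv). Integrating in $t$ and letting $\nu\to\infty$, we see that $W(\theta+\omega t)$ solves \eqref{ode}.

\emph{Rational independence.} Fix a finitely supported integer vector $h\ne0$. If $\omega\cdot h=0$, then $|\Omega^\nu\cdot h|\le C_h\delta_\nu$ for every $\nu$. By Lemma \ref{anti}, applied in each cell, this has probability at most $C_h'\delta_\nu/r_\nu$, which tends to $0$. We discard these countably many null sets.

\emph{Injectivity.} Take real $\theta,\theta'$ with $0<\|\theta-\theta'\|_\infty\le\pi$. By \eqref{kamest} and Cauchy's estimate in $\theta$,
\[
\sup_a|a|^s|W_a(\theta)-W_a(\theta')|\ge\Big(\frac2\pi\epsilon^{6/5}-C\epsilon^{49/40}\Big)\|\theta-\theta'\|_\infty>0.\qedhere
\]
\end{proof}

\section{Application to the wave equation}

Put $\phi_{-n}=\phi_n$ and $z_{-n}=\overline{z_n}$. Then \eqref{nlw} becomes
\begin{equation}\label{zeq}
\dot z_a=\ii\lambda_az_a+\frac{\ii}{2\lambda_a}\langle f(\cdot,u),\phi_a\rangle,\qquad u=\sum_{a\in\mathbb Z^*}z_a\phi_a .
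\end{equation}
The energy norm is equivalent to $(\sum a^2|z_a|^2)^{1/2}$. We also use \eqref{zeq} for complex $V$ and for points $z$ which are not physical. For this we assume (H1) and the following hypothesis.
\begin{enumerate}
\item[(H0)] The $\phi_n(V)\in L^\infty$ are holomorphic on $\Pi(1/C_0)$ and real for real $V$. Moreover $|\lambda_n|\ge n/C_0$, $\ \|\phi_n\|_{L^\infty}\le C_0$, and $\sum_n|\langle g,\phi_n\rangle|^2\le C_0\|g\|_{L^2}^2$ for all $g\in L^2$.
\end{enumerate}
By (H0) and the Cauchy--Schwarz inequality, on any time interval and for any integer $q\ge0$,
\begin{equation}\label{bessel}
\sum_a|\lambda_a|^{-1}\|\langle g,\phi_a\rangle\|_{H^q_t}\le C\|g\|_{H^q_tL^2_x}.
\end{equation}
In particular \eqref{zeq} is locally well posed for small data in $\ell^1$.

For $\mu\in\mathbb C$ and a function $g$ on $[-1,1]$, let $y=\mathcal G_\mu g$ be the solution of
\[
\dot y=\ii\mu y+g,\qquad\int\chi(t)e^{-\ii\mu t}y(t)\,dt=0 .
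\]

\begin{lem}\label{lem:G}
If $|\operatorname{Im}\mu|\le C_0$, then $\|\mathcal G_\mu g\|_{C^q}\le C_q\|g\|_{H^q}$, uniformly in $\operatorname{Re}\mu$.
\end{lem}

\begin{proof}
Every solution of $\dot y=\ii\mu y+g$ satisfies $\|y\|_{L^\infty}\le C(|\int\chi e^{-\ii\mu t}y|+\|g\|_{L^1})$. We apply this to $y^{(k)}$, $k\le q$, which solves the equation with source $g^{(k)}$. We have $y^{(k)}=(\ii\mu)^ky+\sum_{l<k}(\ii\mu)^{k-1-l}g^{(l)}$. Integrating by parts,
\[
\int\chi e^{-\ii\mu t}y^{(k)}dt=\sum_{l<k}\int e^{-\ii\mu t}\big(\chi g^{(l)}\big)^{(k-1-l)}dt=O(\|g\|_{H^q}).\qedhere
\]
\end{proof}

\begin{lem}\label{lem:avg}
Assume \emph{(H0)} and \emph{(H1)}. For each small $w\in\ell^1$ there is a unique small solution $z[w]\in C([-1,1];\ell^1)$ of \eqref{zeq} whose averaged amplitudes at $t=0$ equal $w$. Put $\mathcal S(w)=z[w](0)$.
\begin{enumerate}
\item[(i)] The map $w\mapsto\mathcal S(w)-w$ is Lipschitz from $\ell^1$ to the energy space.
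\item[(ii)] There is a system \eqref{ode} which satisfies \emph{(H3)} for every $s$, with a constant depending on $s$, and has the following property. If $w(t)$ is a solution of it which is small in $\ell^1$, then $\mathcal S(w(t))$ solves \eqref{zeq} and has averaged amplitudes $w(t)$.
\end{enumerate}
\end{lem}

\begin{proof}
The conditions on $z=z[w]$ are equivalent to
\begin{equation}\label{fix}
z_a=e^{\ii\lambda_at}w_a+\frac{\ii}{2\lambda_a}\mathcal G_{\lambda_a}\langle f(\cdot,u),\phi_a\rangle .
\end{equation}
By \eqref{bessel} this is a contraction for small $w$. Claim (i) follows from \eqref{fix} and the Bessel inequality in (H0). Let $u[w]=\sum z_a[w]\phi_a$ and define
\begin{equation}\label{defX}
X_a(w)=\frac1{2\lambda_a}\int\chi(t)e^{-\ii\lambda_at}\langle f(\cdot,u[w](t)),\phi_a\rangle\,dt .
\end{equation}
By \eqref{bessel}, $X$ is Lipschitz near $0$ in $\ell^1$.

Let $w(t)$ be a small solution of \eqref{ode}, and fix $t_0$. The solution $z[w(t_0)]$ extends a little beyond $[-1,1]$. Let $\tilde w(\tau)$ be its averaged amplitudes, for small $|\tau|$. By uniqueness its translate by $\tau$ is $z[\tilde w(\tau)]$. Differentiating the definition of $\tilde w$ then shows that $\tilde w$ solves \eqref{ode}. Hence $\tilde w(\tau)=w(t_0+\tau)$, and
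\[
\mathcal S(w(t_0+\tau))=z[w(t_0)](\tau)
\]
for small $|\tau|$. So $\mathcal S(w(t))$ solves \eqref{zeq}. By uniqueness for \eqref{zeq} the identity extends to $|\tau|\le1$, and so the averaged amplitudes at $t_0$ are $w(t_0)$.

It remains to expand $X$. Fix an integer $q\ge2s$ and let $\mathcal B$ be the algebra $C^q([-1,1];L^\infty)$. For words of length one put $u_{(a)}=e^{\ii(\lambda_a-a)t}\phi_a$; these are bounded in $\mathcal B$. For longer words put
\[
\mathsf f_{\ba}=\sum_{k\ge2}f_k\sum_{\ba=\ba^1\cdots\ba^k}u_{\ba^1}\cdots u_{\ba^k},\qquad
u_{\ba}=\sum_{c\in\mathbb Z^*}\frac{\ii\phi_c}{2\lambda_c}\,\mathcal G_{\lambda_c-\Sigma\ba}\langle\mathsf f_{\ba},\phi_c\rangle .
\]
The inner sum runs over the ways of cutting $\ba$ into $k$ nonempty consecutive words. By Lemma \ref{lem:G} and \eqref{bessel}, $\|u_{\ba}\|_{\mathcal B}\le C\|\mathsf f_{\ba}\|_{\mathcal B}$, uniformly in $\ba$. So for words of length $d$, $\|u_{\ba}\|_{\mathcal B}$ is at most the $d$-th Taylor coefficient of the analytic solution $y(x)$, $y(0)=0$, of $y=Cx+\sum_{k\ge2}(Cy)^k$. Hence $\|u_{\ba}\|_{\mathcal B}+\|\mathsf f_{\ba}\|_{\mathcal B}\le C^d$.

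Since $\mathcal G_\mu(e^{\ii nt}g)=e^{\ii nt}\mathcal G_{\mu-n}g$, uniqueness in \eqref{fix} gives
\[
u[w]=\sum_{\ba}w_{a_1}\cdots w_{a_d}\,e^{\ii t\Sigma\ba}u_{\ba} .
\]
Therefore $X$ has the form \eqref{ode}, with
\[
X_{a,\ba}=\frac1{2\lambda_a}\int e^{\ii t(\Sigma\ba-a)}\,\chi(t)e^{\ii(a-\lambda_a)t}\langle\mathsf f_{\ba}(t),\phi_a\rangle\,dt .
\]
Integrating by parts $q$ times gives the bound in (H3). As $\chi$ is even, induction on $d$ gives $u_{-\ba}(t)=u_{\ba}(-t)$, and for real $V$ also $u_{-\ba}=\overline{u_{\ba}}$. The same identities hold for $\mathsf f_{\ba}$. They imply that $X_{-a,-\ba}=-X_{a,\ba}$, and that $X_{a,\ba}$ is real for real $V$.
\end{proof}

The proofs below use conditioning. The set of potentials and data for which (1)--(3) hold is the projection of a Borel subset of a Polish space, obtained by adjoining $(U,\omega)$. It is therefore universally measurable, and Fubini's theorem applies.

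\begin{proof}[Proof of Theorem \ref{main}]
\emph{Reduction to boxes.} We identify $V$ with $(V_n)\in\ell^2$. By Lemma \ref{spec} and separability, there are finitely many points $V^l$ and constants $C_l$ with two properties. The conclusions of that lemma hold on $\|V-V^l\|_\infty<2/C_l$. The balls $\|V-V^l\|_\infty<1/(2C_l)$ cover $\mathcal E$ up to probability $\vartheta/3$.

Write $Y_n=Y_n'Y_n''$ with all factors independent, where $Y_n''$ is uniform on $[-1,1]$ and $Y_n'$ has density $\sqrt{2/\pi}\,y^2e^{-y^2/2}$ on $y>0$. For large $C$, with probability at least $1-\vartheta/3$,
\[
1/(Cn)\le Y_n'\le C\ln(n+1)\qquad\text{for all }n .
\]
We restrict to this event. Cut $[-1,1]$ into $M$ equal intervals. Condition on all the $Y'_n$, and on the intervals which contain the $Y_n''$. Then $V$ is uniform on a box $\Pi\subset\ell^2$ with sides $2\kappa n^{-\beta}Y_n'/M$. Choose $M$ so that all sides are shorter than every $1/(2C_l)$. A box which meets one of the covering balls then satisfies (H0)--(H2), with $\alpha=\beta+1$ and a common constant $C_0$. By Lemma \ref{lem:avg} it satisfies (H3), after $C_0$ is enlarged. We set $s_0=2K+2/p$.

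\emph{The initial point.} In case (a), $w^0$ is the given sequence. In case (b) we solve, also for complex $V$,
\[
z_a(t)=\frac{\ii}{2\lambda_a}\int_{-2}^te^{\ii\lambda_a(t-t')}\langle f(\cdot,u)-g,\phi_a\rangle\,dt',\qquad-3\le t\le1,
\]
among functions vanishing for $t\le-2$. On such functions the integral operator commutes with $\partial_t$. By \eqref{bessel} the equation is a contraction for the norm $\sum_a\|z_a\|_{C^s}$. The solution has norm at most $C\epsilon$ and is holomorphic in $V$. Integrating by parts in Definition \ref{def:w} gives $|w_a^0(V)|\le C\epsilon|a|^{-s}$.

In case (c) we translate time so that the data are given at $t=-1$. Let $\tilde u$ solve $\tilde u_{tt}=\tilde u_{xx}-m\tilde u-f(\tilde u)$ on the line with these data. By finite speed of propagation there is $\tau\in(0,1)$ such that, for $|t+1|\le\tau$, $\tilde u$ is supported in the part of $(0,\pi)$ where $\psi=0$. Let $\zeta(t)$ be smooth, equal to $0$ near $(-\infty,-1-\tau]$ and to $1$ near $[-1,\infty)$. Up to time $-1$, the function $\zeta\tilde u$ is the solution driven from rest by
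\[
g=2\zeta'\tilde u_t+\zeta''\tilde u+f(\zeta\tilde u)-\zeta f(\tilde u).
\]
This force does not depend on $(V_n)$, and $\|g\|_{H^s(\mathbb R;L^2)}\le C\epsilon$. So (c) reduces to (b).

\emph{Conclusion.} We apply Theorem \ref{kam}, with $C\epsilon$ in place of $\epsilon$, on each box which meets a covering ball. For small $\epsilon$ its exceptional set has measure less than $\vartheta/3$. Put $U=\mathcal S\circ W$. By \eqref{kamest} and Lemma \ref{lem:avg}(i), $U$ is continuous into the energy space. Claims (1)--(3) follow from Lemma \ref{lem:avg}(ii) and the injectivity of $\mathcal S$. The margins in the exponents absorb the constants and the time translation in case (c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (i), use case (a) with $w_n(0)=\epsilon_ln^{-s}$, $\vartheta=2^{-l}$ and suitable $\epsilon_l\to0$, and apply the Borel--Cantelli lemma. The bound given by (2) extends from the dense orbit to the torus. For (ii), integrate case (a) against $\mu$, and use Fubini's theorem and Markov's inequality.
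\end{proof}

\begin{proof}[Proof of Theorem \ref{mult}]
Here $\lambda_n=\sqrt{n^2+V_n}$ and $\phi_n=\sqrt{2/\pi}\sin nx$. Cut the $n$-th interval $[0,1]$ into $100n$ equal parts, and condition on the parts which contain the $V_n$. Each resulting box satisfies (H0)--(H2) with uniform constants. Indeed we may take $\alpha=1$, $\mathcal T=I$ and $\gamma_n=2\lambda_n(V^0)$, where $V^0$ is the centre of the box.

The norm $|z|_s=\sup|a|^s|z_a|$ is an algebra norm for convolution, up to a constant, and $f$ is odd. Hence $|\langle f(u),\phi_a\rangle|\le C|z|_s^3|a|^{-s}$. So Duhamel's formula on $[-1,1]$ and equation \eqref{fix} are both contractions in this norm. It follows that $|z(t)-w(t)|_s\le C\epsilon^3$ whenever $|z(t)|_s$ or $|w(t)|_s$ is $O(\epsilon)$. In particular $w^0(V)$ is holomorphic and $|w^0|_s\le C\epsilon$. Theorem \ref{kam} and Lemma \ref{lem:avg} now give the result.
\end{proof}

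\section{Measure estimates and a spectral lemma}

In the first two lemmas, $\cC$ is a cell of step $\nu$ on which (A$_\nu$) holds, and $\mathbb P_{\cC}$ is the uniform probability on $\cC$.

\begin{lem}\label{anti}
Let $h$ be an integer vector with $\sum|h_n|\le L$ and $h_n\ne0$ for some $n\le L$. Then for all $c\in\mathbb R$ and $t>0$,
\[
\mathbb P_{\cC}\big(|\Omega\cdot h-c|\le t\big)\le CL^{3+2\alpha}\,t/r .
\]
\end{lem}

\begin{proof}
Put $y_n=h_n/\gamma_n$ and $L'=2C_0^2L^2$. Then $\|y\|_1\ge1/(C_0L)$, and $\sum_{n>L'}|y_n|\le C_0L/L'\le\|y\|_1/2$. Let $x_n=\operatorname{sgn}y_n$ for $n\le L'$ and $x_n=0$ otherwise, and let $e=\mathcal Tx$. By (H2) and (A$_\nu$), $\|D_V(\gamma_n\Omega_n)_n\mathcal T-I\|\le1/8$ on $\cC$. Hence on $\cC$
\[
\partial_e(\Omega\cdot h)\ge\frac12\|y\|_1-\frac18\|y\|_1\ge\frac1{4C_0L}.
\]
So on each line $V+\tau e$, the values of $\tau$ which belong to the event have measure at most $8C_0Lt$.

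Let $l_n$ be the length of the $n$-th side of $\cC$, so that $1/l_n\le2C_0n^\alpha/r$. Each line enters $\cC$ through a face $\{V_n=\text{const}\}$ with $e_n\neq0$. Integrating over these faces, we bound the probability by
\[
8C_0Lt\sum_{n\le C_0L'}\frac{|e_n|}{l_n}\le CL\,(L')^{1+\alpha}\,\frac tr.\qedhere
\]
\end{proof}

\begin{lem}\label{badprob}
For each short class $(\cM_{\ell k},j)$, the subcells on which it is bad have total $\mathbb P_{\cC}$-measure at most $r^{1/3}$.
\end{lem}

\begin{proof}
Write $h_a=\ell+\mathbf 1_{a-j}-\mathbf 1_a$. The set $\cC_+(r_+)$ is convex, lies in $\cC(r/2)$, and has diameter at most $3r^4$. On it $\Omega\cdot h_a$ varies by at most $CN_+r^4\le r^3$. So if the class is bad on $\cC_+$, there is $a$ with $h_a\ne0$ and $|\Omega\cdot h_a|<2r^3$ on all of $\cC_+$.

If $|a|>3N_+$, then
\begin{equation}\label{far}
\Omega\cdot h_a=\Omega\cdot\ell-j+O(1/|a|).
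\end{equation}
In this case $\ell\ne0$. Otherwise \eqref{far} would force $j=0$, and hence $h_a=0$. Therefore $h_a$ has a nonzero entry with index at most $N_+$. If $|a|\le3N_+$, then $h_a$ is supported in $[1,4N_+]$. In both cases Lemma \ref{anti} applies to $h_a$ with $L=4N_+$.

We use this for each $|a|<r^{-3/2}$. For $|a|\ge r^{-3/2}$, \eqref{far} gives the single condition $|\Omega\cdot\ell-j|\le Cr^{3/2}$ with $\ell\neq0$, and we apply Lemma \ref{anti} to $\ell$. The total measure is at most
\[
CN_+^{3+2\alpha}\,\frac{r^{-3/2}r^3+r^{3/2}}r\le C\delta^{-6p/5}r^{1/2}\le r^{1/3},
\]
because $6p/5<1/240$.
\end{proof}

\begin{lem}\label{spec}
For almost every $V^0\in\mathcal E$ there is $C_0$ with the following property. The functions $\lambda_n$ and $\phi_n$ of the potential \eqref{pot} extend holomorphically to the complex ball $\|V-V^0\|_\infty<2/C_0$, and the conditions in \emph{(H0)--(H2)} hold on this ball.
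\end{lem}

\begin{proof}
\emph{Step 1: holomorphic extension.} Let $V^0\in\ell^2$ be any real sequence, and let $\mu_n^0$, $\phi_n^0$ be its eigenvalues and eigenfunctions. Put $\mathsf e_n=\sqrt{2/\pi}\sin nx$. For an $L^2$ potential the Dirichlet eigenvalues are simple, $\mu_n^0=n^2+O(1)$, and $\phi_n^0=\mathsf e_n+O(1/n)$ uniformly in $x$ \cite[Chapter 2]{PT87}. Let $\|\cdot\|_{\mathcal W}$ be the $\ell^1$ norm of the sine or cosine coefficients. The identity $(\mu_n^0-k^2)\langle\phi_n^0,\mathsf e_k\rangle=\langle V^0(x)\phi_n^0,\mathsf e_k\rangle$ and the Cauchy--Schwarz inequality give $\|\phi_n^0-\mathsf e_n\|_{\mathcal W}=O(1/n)$. So for complex $h\in\ell^\infty$ the numbers
\[
Q_{nk}=\sum_lh_l\int_0^\pi\psi\,\phi_n^0\phi_k^0\cos lx\,dx
\]
satisfy $|Q_{nk}|\le C\|h\|_\infty$. We also have $\sum_{k\ne n}|\mu_n^0-\mu_k^0|^{-1}\le C\ln(n+1)/n$. For small $\|h\|_\infty$, uniformly in $n$, the equations
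\[
y_n=1,\qquad y_k=\frac{(Qy)_k}{\mu_n^0-\mu_k^0+(Qy)_n}\quad(k\ne n)
\]
are therefore a contraction on $\sum_{k\neq n}|y_k|\le1$. For $V=V^0+h$ put
\[
\mu_n=\mu_n^0+(Qy)_n,\qquad\phi_n=\Big(\sum_ky_k^2\Big)^{-1/2}\sum_ky_k\phi_k^0 .
\]
These are holomorphic in $h$ and real for real $h$, and
\begin{equation}\label{pert}
\mu_n=\mu_n^0+Q_{nn}+O(\|h\|_\infty^2),\qquad\|\phi_n-\phi_n^0\|_{\mathcal W}\le C\|h\|_\infty\frac{\ln(n+1)}n .
\end{equation}
In particular $\sum\|\phi_n-\phi_n^0\|_{L^2}^2<1$ for small $h$, which gives the Bessel inequality in (H0). For real $h\in\ell^2$ the $\phi_n$ are orthonormal eigenfunctions with eigenvalues $\mu_n$. They are complete by the same bound, and their signs are the prescribed ones by continuity. If $V^0\in\mathcal E$, then (H0) and (H1) follow with $\lambda_n=\sqrt{\mu_n}$.

\emph{Step 2: the derivative is almost surely invertible.} Define $\iota:\ell^\infty\to\ell^\infty$ by $(\iota x)_{2k}=x_k$ and $(\iota x)_{2k-1}=0$. Let $\mathcal D(V)$ be the operator on $\ell^\infty$ with matrix
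\[
\mathcal D_{nk}=\int_0^\pi\psi\,\phi_n^2\cos2kx\,dx .
\]
By \eqref{pert}, $D_V\mu(V^0)\,\iota=\mathcal D(V^0)$. If $\phi_n$ is replaced by $\mathsf e_n$, the symmetry $x\mapsto\pi-x$ allows us to replace $\psi$ by $1$, and the matrix becomes $-\frac12I$. So $\mathcal D=-\frac12I+\mathcal K$, where the $n$-th row of $\mathcal K$ has $\ell^1$ norm $O(\ln(n+1)/n)$. Thus $\mathcal K$ is compact. It is holomorphic near every real point of $\ell^2$, and $\mathcal K(0)=0$. Hence there is $\kappa_0>0$ such that $\mathcal D(V)$ is invertible when $\|V\|_\infty<\kappa_0$.

Fix $L$ and a tail $(V_n)_{n>L}$ with $\sup_{n>L}|V_n|<\kappa_0$. As a function of $(V_1,\dots,V_L)\in\mathbb R^L$, $\mathcal D$ is invertible at the origin. By the analytic Fredholm theorem, it is invertible outside a discrete set on each line through the origin. So it is invertible almost everywhere in $\mathbb R^L$. Letting $L\to\infty$, we conclude that $\mathcal D(V^0)$ is invertible almost surely.

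\emph{Step 3: condition (H2).} Let $V^0\in\mathcal E$ be such a point. There $\mathcal D^{-1}=-2I+2\mathcal K\mathcal D^{-1}$. Let $P_L$ be the projection on the first $L$ coordinates, and put
\[
\gamma_n=2\lambda_n(V^0),\qquad\mathcal T=\iota\big(-2I+2P_L\mathcal K\mathcal D^{-1}\big).
\]
At $V^0$ we have $D_V(\gamma_n\lambda_n)=D_V\mu_n$. Since $P_L\mathcal K\to\mathcal K$ in norm, $\|D_V(\gamma_n\lambda_n)_n\mathcal T-I\|\le1/20$ at $V^0$ for large $L$. By Cauchy's estimate the bound $1/10$ holds on a ball around $V^0$. The support condition holds as soon as $C_0\ge2L$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM93} M. Aizenman and S. Molchanov, \emph{Localization at large disorder and at extreme energies: an elementary derivation}, Comm. Math. Phys. 157 (1993).

\bibitem{BG06} D. Bambusi and B. Gr\'ebert, \emph{Birkhoff normal form for partial differential equations with tame modulus}, Duke Math. J. 135 (2006).

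\bibitem{BGR24} J. Bernier, B. Gr\'ebert and T. Robert, \emph{Infinite dimensional invariant tori for nonlinear Schr\"odinger equations}, arXiv:2412.11845.

\bibitem{BP26} J. Bernier and M. Procesi, \emph{Lagrangian invariant tori for completely resonant nonlinear Schr\"odinger equations}, arXiv:2610.26044.

\bibitem{BBP14} M. Berti, L. Biasco and M. Procesi, \emph{KAM for reversible derivative wave equations}, Arch. Ration. Mech. Anal. 212 (2014).

\bibitem{BB06} M. Berti and P. Bolle, \emph{Cantor families of periodic solutions for completely resonant nonlinear wave equations}, Duke Math. J. 134 (2006).

\bibitem{BCGP24} L. Biasco, L. Corsi, G. Gentile and M. Procesi, \emph{Asymptotically full measure sets of almost-periodic solutions for the NLS equation}, preprint (2024).

\bibitem{BMP21} L. Biasco, J. E. Massetti and M. Procesi, \emph{Almost periodic invariant tori for the NLS on the circle}, Ann. Inst. H. Poincar\'e C 38 (2021).

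\bibitem{BMP23} L. Biasco, J. E. Massetti and M. Procesi, \emph{Small amplitude weak almost periodic solutions for the 1d NLS}, Duke Math. J. 172 (2023).

\bibitem{B96} J. Bourgain, \emph{Construction of approximative and almost periodic solutions of perturbed linear Schr\"odinger and wave equations}, Geom. Funct. Anal. 6 (1996).

\bibitem{B05} J. Bourgain, \emph{On invariant tori of full dimension for 1D periodic NLS}, J. Funct. Anal. 229 (2005).

\bibitem{C24} H. Cong, \emph{The existence of full dimensional KAM tori for nonlinear Schr\"odinger equation}, Math. Ann. 390 (2024).

\bibitem{CY21} H. Cong and X. Yuan, \emph{The existence of full dimensional invariant tori for 1-dimensional nonlinear wave equation}, Ann. Inst. H. Poincar\'e C 38 (2021); arXiv:1905.08398.

\bibitem{DJY26} Y. Dong, W. Jian and X. Yuan, \emph{Almost-sure quenched KAM tori for nonlinear wave equations with a spatial white-noise potential}, arXiv:2611.26634.

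\bibitem{EK10} L. H. Eliasson and S. B. Kuksin, \emph{KAM for the nonlinear Schr\"odinger equation}, Ann. of Math. 172 (2010).

\bibitem{K87} S. B. Kuksin, \emph{Hamiltonian perturbations of infinite-dimensional linear systems with an imaginary spectrum}, Funct. Anal. Appl. 21 (1987).

\bibitem{K04} S. B. Kuksin, \emph{Fifteen years of KAM for PDE}, Amer. Math. Soc. Transl. Ser. 2, 212 (2004).

\bibitem{P96} J. P\"oschel, \emph{Quasi-periodic solutions for a nonlinear wave equation}, Comment. Math. Helv. 71 (1996).

\bibitem{P02} J. P\"oschel, \emph{On the construction of almost periodic solutions for a nonlinear Schr\"odinger equation}, Ergodic Theory Dynam. Systems 22 (2002).

\bibitem{PT87} J. P\"oschel and E. Trubowitz, \emph{Inverse Spectral Theory}, Academic Press, 1987.

\bibitem{TL26} Z. Tong and Y. Li, \emph{Nonpersistence of full-dimensional tori with polynomial decay in nonlinear Schr\"odinger equations}, arXiv:2610.22072.

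\bibitem{W90} C. E. Wayne, \emph{Periodic and quasi-periodic solutions of nonlinear wave equations via KAM theory}, Comm. Math. Phys. 127 (1990).

\end{thebibliography}

\end{document}
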